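\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbf E}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sT}{\mathsf T}
\newcommand{\sC}{\mathsf C}
\newcommand{\sP}{\mathsf P}
\newcommand{\fe}{\mathfrak e}
\newcommand{\dd}{\mathrm d}
\newcommand{\dA}{\,\mathrm dA}
\newcommand{\1}{\mathbf 1}
\newcommand{\no}[1]{{:}#1{:}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The complex Grosse--Wulkenhaar model in four dimensions]{Construction of the complex Grosse--Wulkenhaar model in four dimensions via integration by parts}
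\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the ultraviolet cutoff from the self-dual $\Phi^4$ model of a complex field on four-dimensional Moyal space. The noncommutativity is kept finite, and no expansion in the coupling constant or in the genus is used. For $0<\lambda\le1/\pi$ and every positive renormalized mass, the cutoff measures converge, after mass and wave function renormalization, to a non-Gaussian probability measure on tempered distributions. The coupling constant needs no renormalization. For $\lambda<1/\pi$ the two-point function decays with the anomalous exponent $1+\frac1\pi\arcsin(\pi\lambda)$.

We also show that this range is optimal: for $\lambda>1/\pi$ the limit is white noise, whatever the mass counterterm. The proofs treat the ultraviolet limit as a large $N$ limit. Integration by parts expresses all correlation functions through a determinantal process in the plane, for which we prove estimates that are uniform in $N$.
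\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Grosse--Wulkenhaar model \cite{GW05} is the $\Phi^4$ theory on the Moyal space $\R^4_\theta$ with a harmonic potential added to the Laplacian. Like ordinary $\Phi^4_4$, it is just renormalizable. In this paper the field is complex and the potential has its self-dual strength, so that the formal action is
\begin{equation}\label{e:action}
\frac1{64\pi^2}\int_{\R^4}\Big[\bar\phi\Big(-\Delta+\frac{4|x|^2}{\theta^2}+\frac{8m}{\theta}\Big)\phi+\frac\lambda2\,\bar\phi\star\phi\star\bar\phi\star\phi\Big]\dd x,\qquad\lambda>0 .
\end{equation}
This action also belongs to the family of Langmann--Szabo--Zarembo \cite{LSZ}.

For $a\in\mathbb N_0^2$ put $\ell_a=a_1+a_2+1$, so that exactly $\ell$ indices have $\ell_a=\ell$. The harmonic oscillator in \eqref{e:action} has an orthogonal eigenbasis $(f_{ab})$ with eigenvalues $4(\ell_a+\ell_b)/\theta$, such that $f_{ab}\star f_{cd}=\delta_{bc}f_{ad}$, $\bar f_{ab}=f_{ba}$ and $\int f_{ab}=(2\pi\theta)^2\delta_{ab}$. Write $\phi=2\theta^{-1/2}\sum\Phi_{ab}f_{ab}$ and keep the $N=\Lambda(\Lambda+1)/2$ indices with $\ell_a\le\Lambda$. The model with cutoff $\Lambda$ is then the probability measure
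\begin{equation}\label{e:nu}
\dd\nu_{\Lambda,m}\propto\exp\Big(-\Tr(E\Phi\Phi^*)-\Tr(E\Phi^*\Phi)-\frac\lambda2\Tr(\Phi\Phi^*)^2\Big)\dd\Phi,\qquad E=\operatorname{diag}(\ell_a+m),
\end{equation}
on complex $N\times N$ matrices. For $\Phi\sim\nu_{\Lambda,m}$ the renormalized field is
\[
\varphi^\Lambda=Z_\Lambda^{-1/2}\Phi,\qquad Z_\Lambda=\E|\Phi_{00}|^2 .
\]
We extend it by zero and view it in the Hilbert space $\mathcal X$ with squared norm $\sum_{a,b}(\ell_a\ell_b)^{-5}|\varphi_{ab}|^2$. The basis $(f_{ab})$ embeds $\mathcal X$ in the tempered distributions on $\R^4$. The construction problem is to choose $m=m_\Lambda$ so that $\varphi^\Lambda$ has an interacting limit as $\Lambda\to\infty$.

For ordinary lattice $\Phi^4_4$ the scaling limits are Gaussian \cite{ADC}. On Moyal space a different answer has long been expected. The model is renormalizable to all orders \cite{GW05,GMRV}, and Disertori--Gurau--Magnen--Rivasseau \cite{DGMR} showed, working with the complex field, that its beta function vanishes to all orders. This started a constructive program \cite{Riv}. For the real field, Grosse--Wulkenhaar \cite{GW14} derived closed Dyson--Schwinger equations in the planar limit $\theta\to\infty$, and Grosse--Hock--Wulkenhaar \cite{GHW} solved them in terms of a hypergeometric function. The formal genus expansion of the complex model was determined in \cite{BH}. Constructions at finite $\theta$ were given in two dimensions, where the model is super-renormalizable, by Wang \cite{Wang} and by Song--Weber--Wulkenhaar \cite{SWW}. The latter paper states the four-dimensional case as a conjecture. We are not aware of an earlier construction in four dimensions at finite $\theta$, for any $\lambda>0$ and either type of field.

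Here we solve the problem for the complex field, for all values of $\lambda$. The mass counterterm is that of the planar theory, and we define it first. Let $0<\lambda\le1/\pi$ and set
\[
\alpha=\frac1\pi\arcsin(\pi\lambda)\in\Big(0,\frac12\Big],\qquad\varpi(t)=\frac{t-1}{t+1}.
\]
For $\beta>1$ let the function $r_\beta$ and the constant $c_\beta$ solve
\begin{equation}\label{e:planar}
r_\beta(w)=c_\beta+\lambda\int_1^\beta\frac{\varpi(t)r_\beta(t)}{t+w}\,\dd t,\qquad r_\beta(1)=1 .
\end{equation}
This is a cutoff version of the linear equation to which \cite{GHW} reduce the planar Dyson--Schwinger equation. Given a renormalized mass $M>0$, let $\beta=\beta_\Lambda$ be the smallest solution of $M(\beta-1)r_\beta(\beta)=\Lambda+\frac12$, and put
\begin{equation}\label{e:mass}
m_\Lambda=M\Big(c_\beta-\lambda\int_1^\beta\varpi(t)r_\beta(t)\,\dd t\Big).
\end{equation}
These objects are well defined by Lemma \ref{l:planar}.

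\begin{theorem}\label{t:1}
Let $0<\lambda\le1/\pi$ and $M>0$, and let $m=m_\Lambda$ be given by \eqref{e:mass}.
\begin{enumerate}
\item As $\Lambda\to\infty$, $\varphi^\Lambda$ converges in law in $\mathcal X$ to a random field $\varphi$, and all joint moments of its entries converge. Moreover $\E|\varphi_{00}|^2=1$ and $\E|\varphi_{ab}|^{2k}\le k!\,(C\ell_a\ell_b)^k$ for all $k$, with $C=C(\lambda)$.
\item The field $\varphi$ is not Gaussian. For every $a$ one has $\E|\varphi_{aa}|^4<2(\E|\varphi_{aa}|^2)^2$.
\item The following Dyson--Schwinger equation holds, with the same $\lambda$ as in \eqref{e:nu}:
\begin{equation}\label{e:DS}
(\ell_a-\ell_c)(\ell_b-\ell_d)\,\E\big[\varphi_{ad}\bar\varphi_{ab}\varphi_{cb}\bar\varphi_{cd}\big]
=\lambda\,\E\big[|\varphi_{ad}|^2|\varphi_{cb}|^2-|\varphi_{ab}|^2|\varphi_{cd}|^2\big].
\end{equation}
\end{enumerate}
\end{theorem}

The whole sequence converges while the bare coupling stays fixed. This is a non-perturbative form of the vanishing of the beta function.

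Our second result describes the two-point function of the limit. For the free field it would be proportional to $(\ell_a+\ell_b+2M)^{-1}$. We write $\dd A=\dd x\,\dd y/\pi$ and
\begin{equation}\label{e:r}
\vartheta=\frac\pi2(1-\alpha),\qquad\cW=\{z\in\C:|\arg z|>\vartheta\},\qquad r(w)={}_2F_1\Big(\alpha,1-\alpha;2;\frac{1-w}2\Big).
\end{equation}

\begin{theorem}\label{t:2}
Let $\varphi$ be as in Theorem \ref{t:1}.
\begin{enumerate}
\item If $\lambda<1/\pi$, there is $c=c(\lambda,M)>0$ such that, as $\ell_a+\ell_b\to\infty$,
\[
\E|\varphi_{ab}|^2=\frac{c+o(1)}{(\ell_a+\ell_b)^{1+\alpha}}\;\Gamma\Big(\frac{\ell_a}{\ell_a+\ell_b}\Big),
\]
where $\Gamma$ is the positive continuous function on $[0,1]$ given by
\[
\Gamma(t)=\exp\int_\cW\Big(\frac1{(t-z)(1-t-\bar z)}-\frac1{1+|z|^2}\Big)\dA .
\]
\item Let $\Omega^{(1)}$ be the image of $\{\re w>0\}$ under $w\mapsto(w-1)r(w)$. If $M\to\infty$ with $\ell_a/M\to s$ and $\ell_b/M\to t$, where $s,t\in[0,\infty)$, then
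\[
\E|\varphi_{ab}|^2\to\exp\int_{\C\setminus\Omega^{(1)}}\Big(\frac1{(s-z)(t-\bar z)}-\frac1{|z|^2}\Big)\dA .
\]
\end{enumerate}
\end{theorem}

Part (1) shows that the number $\alpha$, found in the planar theory in \cite{GHW}, is the exact anomalous exponent at every finite mass. Part (2) corresponds to $\theta\to\infty$ at fixed physical mass, taken after the cutoff has been removed.

The third result shows that the restriction on $\lambda$ cannot be relaxed.

\begin{theorem}\label{t:3}
Let $\lambda>1/\pi$ and let $(m_\Lambda)$ be any real sequence. Then $\varphi^\Lambda$ converges in law in $\mathcal X$, and in the sense of moments, to a matrix of independent standard complex Gaussian variables.
\end{theorem}

Our argument resembles in outline the work of Shen--Zhu--Zhu \cite{SZZ} on the $O(N)$ linear $\sigma$-model. They use integration by parts to obtain exact relations for the correlation functions. Separately they prove moment bounds that are uniform in $N$. They then identify the limit by solving the limiting Dyson--Schwinger equation and proving that its solution is unique. Since $\Lambda\to\infty$ in \eqref{e:nu} is a large $N$ limit, these three steps have analogues here. Their uniform bounds come from stochastic quantization, and the corresponding equation in our case is critical. We obtain the bounds from an exact formula, proved using Gaussian integration by parts. In its simplest case this formula reads, informally,
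\begin{equation}\label{e:informal}
\E|\Phi_{ab}|^2\ \propto\ \E\prod_i\Big(1+\frac1{(x_a-z_i)(x_b-\bar z_i)}\Big),\qquad x_a=\lambda^{-1/2}\ell_a .
\end{equation}
Here $\{z_i\}$ is a determinantal Coulomb gas filling a half-plane, into which a unit charge has been inserted at each $x_a$. Its density with respect to $\dd A$ is at most one, for all $\Lambda$ and $m$. The only divergence in \eqref{e:informal} therefore comes from $\sum_i|z_i|^{-2}$, and it is absorbed by $Z_\Lambda$.

The following picture, which is not used as a proof, explains the exponent and the threshold. The charges have density $\lambda x$ along the positive axis and they expel the gas from a region around it. A sector $|\arg z|<\vartheta$ balances them exactly when $\sin2\vartheta=\pi\lambda$. The counterterm \eqref{e:mass} selects the root in \eqref{e:r}. The gas then occupies an angle $\pi(1+\alpha)$, which gives the power $1+\alpha$ in \eqref{e:informal}. For $\lambda>1/\pi$ there is no root, and the gas is pushed to infinity.

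Several ingredients come from other subjects. Dualities between Ginibre characteristic polynomials and matrix integrals appear in \cite{AV,Gre,LZ}, and our proof of Lemma \ref{l:dual} adapts the heat equation argument of \cite{Gre}. Products as in \eqref{e:informal} were obtained from the Schur decomposition by Chalker--Mehlig \cite{CM}, and in matrix form in \cite{EP}. The operator \eqref{e:T} below is a Capelli determinant of the kind studied in \cite{MTV}. The description of a Coulomb gas by a Schwarz function \cite{WZ}, and the use of obstacle functions with $\bar\partial$ estimates \cite{AHM}, are standard for normal random matrices. Our contribution is to connect these tools with all the correlation functions of \eqref{e:nu}, and to control them uniformly in the cutoff.

The real field is not covered: our duality uses that $\Phi$ and $\Phi^*$ are independent variables. We also do not treat the model away from the self-dual point.

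\subsection*{Structure of the paper}
Section \ref{s:uni} proves uniform estimates for products over a determinantal process. In Section \ref{s:ibp} we integrate by parts and express the correlation functions through such products. Section \ref{s:lim} proves that the process converges as $\Lambda\to\infty$ and deduces Theorem \ref{t:1}. Theorems \ref{t:2} and \ref{t:3} are proved in Sections \ref{s:two} and \ref{s:triv}. Appendix \ref{s:app} compares the discrete charges with a continuous line charge.

\subsection*{Notations}
We write $a\lesssim b$ for $a\le Cb$. Constants may always depend on $\lambda$, and never on $\Lambda$ or $m$ unless we say so. We set
\[
\delta=\lambda^{-1/2},\qquad x_a=\delta\ell_a,\qquad h_{ab}(z)=\frac1{(x_a-z)(x_b-\bar z)},\qquad v(z)=\frac1{1+|z|^2}.
\]
The Fock space $\cF$ consists of the entire functions in $L^2(e^{-|z|^2}\dd A)$. Its elements satisfy $|f(z)|^2\le\|f\|^2e^{|z|^2}$. The trace and Hilbert--Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$. The regularized determinant $\det_2(1+Q)=\det(1+Q)e^{-\Tr Q}$ extends continuously to Hilbert--Schmidt operators \cite[Chapter 9]{Sim}. Finally $\partial_{ab}=\partial/\partial\Phi_{ab}$ and $\bar\partial_{ab}=\partial/\partial\bar\Phi_{ab}$.

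\section{Uniform estimates from determinantal processes}\label{s:uni}

In this section we define renormalized products over a determinantal process and bound them independently of the process. Here $\lambda>0$ is arbitrary.

Let $\cH$ be a closed subspace of $\cF$. Denote by $\sP$ the orthogonal projection of $L^2(e^{-|z|^2}\dd A)$ onto $\cH$ and by $K$ its kernel, and put
\[
\rho(z)=K(z,z)e^{-|z|^2}=\sup\big\{|f(z)|^2e^{-|z|^2}:f\in\cH,\ \|f\|\le1\big\}\le1 .
\]
Let $\{z_i\}$ be the point process with correlation functions $\det[K(z_i,z_j)]$ with respect to $e^{-|z|^2}\dd A$, and write $\E_\cH$ for its expectation. We recall from \cite{ST,HKPV} that, for compactly supported $g$ with $\int|g|\rho\dA<\infty$,
\begin{equation}\label{e:fred}
\E_\cH\prod_i(1+g(z_i))=\det(1+\sP g\sP),\qquad\Tr\sP g\sP=\int g\rho\dA .
\end{equation}
We also have
\begin{equation}\label{e:norms}
\|\sP g\sP\|_1\le\int|g|\rho\dA,\qquad\|\sP g\sP\|_2^2\le\int|g|^2\rho\dA .
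\end{equation}
If $g\ge-1$, the eigenvalues of $\sP g\sP$ are at least $-1$, and so
\begin{equation}\label{e:poisson}
\E_\cH\prod_i(1+g(z_i))\le\exp\int g\rho\dA .
\end{equation}

\begin{lemma}\label{l:schwarz}
If all elements of $\cH$ vanish to order at least $j$ at $x\in\R$, then
\[
\rho(z)\le e\,|z-x|^{2j}\max_{|z'-x|=1}\rho(z')\qquad\text{for }|z-x|\le1 .
\]
\end{lemma}
\begin{proof}
The function $F(\zeta)=f(x+\zeta)e^{-x\zeta-x^2/2}$ satisfies $|F(\zeta)|^2e^{-|\zeta|^2}=|f(x+\zeta)|^2e^{-|x+\zeta|^2}$. Apply the maximum principle to $F(\zeta)/\zeta^j$.
\end{proof}

Fix a finite set $S\subset\mathbb N_0^2$ containing $0$. We call $\cH$ \emph{$S$-admissible} if all its elements are divisible by $\prod_{a\in S}(z-x_a)$. Let $\cP_{S,k}$ be the space of holomorphic polynomials in $(\Phi_{ab})_{a,b\in S}$ that are homogeneous of degree $k$. We give it the inner product $\langle f,g\rangle=\E[\overline{f(G)}g(G)]$, where $G$ has independent standard complex Gaussian entries. On this finite-dimensional space define
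\begin{equation}\label{e:T}
\sT(z)=\sum_{\substack{I,I'\subset S\\|I|=|I'|}}\frac{\det(\Phi_{ab})_{a\in I,b\in I'}\,\det(\partial_{ab})_{a\in I,b\in I'}}{\prod_{a\in I}(x_a-z)\prod_{b\in I'}(x_b-\bar z)},
\end{equation}
where the empty sets contribute the identity. Enlarging $S$ in this sum does not change its action on $\cP_{S,k}$. For $R>0$ set
\[
\sC_R(\cH)=\exp\Big(-k\int_{|z|\le R}v\rho\dA\Big)\,\E_\cH\prod_{|z_i|\le R}\sT(z_i).
\]
The factors of such operator products are always taken in uniformly random order.

\begin{proposition}\label{p:C}
For fixed $S$ and $k$, the limit $\sC(\cH)=\lim_{R\to\infty}\sC_R(\cH)$ exists, uniformly over all $S$-admissible $\cH$. If $\cH_j$ and $\cH$ are $S$-admissible and their kernels satisfy $K_j\to K$ pointwise, then $\sC(\cH_j)\to\sC(\cH)$.
\end{proposition}
\begin{proof}
Constants may depend on $S$ and $k$. Write $\sT=e^{kv}(1+B)$. Since $\sum_{a,b}\Phi_{ab}\partial_{ab}=k$ on $\cP_{S,k}$, we have $\|B(z)\|=O(|z|^{-3})$ at infinity. Near a point $x$ that occurs $j$ times among $(x_a)_{a\in S}$, formula \eqref{e:T} and Lemma \ref{l:schwarz} give
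\begin{equation}\label{e:pole}
\|B(z)\|\lesssim|z-x|^{-2j},\qquad\rho(z)\lesssim|z-x|^{2j}.
\end{equation}
Put $Y_R=\sum_{|z_i|\le R}v(z_i)-\int_{|z|\le R}v\rho\dA$. For $R<R'$, expanding the products gives
\[
\|\sC_{R'}-\sC_R\|\le\E_\cH\big[F\,(e^\Xi-1)\big],
\]
where
\[
F=e^{kY_R}\prod_{|z_i|\le R}(1+\|B(z_i)\|),\qquad\Xi=k|Y_{R'}-Y_R|+\sum_{R<|z_i|\le R'}\log(1+\|B(z_i)\|).
\]
Let $p=1+1/(2|S|)$ and let $q$ be its conjugate exponent. By \eqref{e:poisson},
\[
\log\E_\cH F^p\le\int\big|e^{pkv}(1+\|B\|)^p-1-pkv\big|\,\rho\dA\lesssim1 .
\]
Indeed, the integrand is $O(|z|^{-3})$ at infinity and $O(|z-x|^{-1})$ near each pole, by \eqref{e:pole}. In the same way, treating the two signs of $Y_{R'}-Y_R$ separately, we get $\E_\cH e^{t\Xi}\le2e^{C_t/R}$ for all $t>0$ and large $R$. For $t\ge q$ it follows that
\[
\E_\cH(e^\Xi-1)^q\le\E_\cH e^{q\Xi}-1\le(2e^{C_t/R})^{q/t}-1 .
\]
The right side tends to zero if we let $R\to\infty$ and then $t\to\infty$. H\"older's inequality now proves the uniform convergence.

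For fixed $R$ we have
\[
\E_\cH\prod_{|z_i|\le R}\sT(z_i)=\sum_{n\ge0}\frac1{n!}\int_{\{|z|\le R\}^n}(\sT(z_1)-1)\cdots(\sT(z_n)-1)\det[K(z_i,z_l)]\prod_{i=1}^ne^{-|z_i|^2}\dd A(z_i).
\]
By Hadamard's inequality and \eqref{e:pole}, the $n$-th integrand is bounded by $C_R^n$. Hence $\sC_R(\cH_j)\to\sC_R(\cH)$ by dominated convergence, and the second claim follows.
\end{proof}

On powers of a single entry the operator $\sC(\cH)$ is explicit. Put $\kappa(\cH)=\langle\Phi_{00},\sC(\cH)\Phi_{00}\rangle$.

\begin{proposition}\label{p:mom}
Let $\cH$ be $S$-admissible and $a,b\in S$. Then $Q_{ab}=\sP h_{ab}\sP$ is Hilbert--Schmidt and
\begin{equation}\label{e:det2}
\langle\Phi_{ab}^k,\sC(\cH)\Phi_{ab}^k\rangle=k!\,{\det}_2(1+kQ_{ab})\exp\Big(k\int(h_{ab}-v)\rho\dA\Big).
\end{equation}
Moreover, with $C$ depending only on $\lambda$,
\begin{equation}\label{e:mom}
|\langle\Phi_{ab}^k,\sC(\cH)\Phi_{ab}^k\rangle|\le k!\,(C\ell_a\ell_b)^k,\qquad\kappa(\cH)\ge1/C .
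\end{equation}
\end{proposition}
\begin{proof}
By Lemma \ref{l:schwarz}, $|h_{ab}|\rho$ is locally bounded, and $|h_{ab}|^2$ is integrable at infinity. So by \eqref{e:norms} the trace class operators $\sP h_{ab}\1_{|z|\le R}\sP$ converge in Hilbert--Schmidt norm. Their limit is what we mean by $Q_{ab}$. Since $\sT(z)\Phi_{ab}^k=(1+kh_{ab}(z))\Phi_{ab}^k$, formula \eqref{e:det2} follows from \eqref{e:fred}.

By \eqref{e:poisson}, the modulus of \eqref{e:det2} is at most $k!\exp(k\int(|h_{ab}|-v)\rho\dA)$. We use $|h_{ab}|\le\frac12(h_{aa}+h_{bb})$ and split $\int(h_{aa}-v)\rho\dA$ into three regions.
\begin{itemize}
\item The disc $|z-x_a|\le1$ contributes at most $e$, by Lemma \ref{l:schwarz}.
\item The annulus $1\le|z-x_a|\le3(1+x_a)$ contributes at most $2\log(3+3x_a)$.
\item In the remaining region $|h_{aa}-v|\lesssim(1+x_a)|z|^{-3}$, which contributes $O(1)$.
\end{itemize}
This proves the first bound. For the second, Jensen's inequality gives
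\[
\log\kappa(\cH)\ge-\int|\log(1+h_{00})-v|\dA>-\infty.\qedhere
\]
\end{proof}

\section{Integration by parts and product formula}\label{s:ibp}

In this section we derive exact identities at a fixed cutoff, for all $\lambda>0$ and $m\in\R$. The first is a version of the four-point relation of \cite{GW14} and uses the Ward identity of \cite{DGMR}.

\begin{lemma}\label{l:DS}
Equation \eqref{e:DS} holds for $\varphi^\Lambda$ whenever $\ell_a,\ell_b,\ell_c,\ell_d\le\Lambda$.
\end{lemma}
\begin{proof}
By homogeneity we may work with $\Phi$. Both sides vanish if $a=c$ or $b=d$, so we exclude these cases. We prove the identity for every real diagonal $E$, with $(E_a-E_c)(E_b-E_d)$ on the left. By continuity we may assume that the $E_p$ are distinct.

Let $e^{-\mathcal A}$ be the weight in \eqref{e:nu} and $W=\Phi\Phi^*$. For a divergence-free linear vector field $V$, integration by parts gives $\E[VO]=\E[O\,V\mathcal A]$ for all polynomials $O$. For $V_{ap}=\sum_j(\Phi_{pj}\partial_{aj}-\bar\Phi_{aj}\bar\partial_{pj})$ with $p\neq a$, this reads
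\begin{equation}\label{e:ward}
\E[V_{ap}O]=(E_a-E_p)\,\E[W_{pa}O].
\end{equation}
Next take $V=\Phi_{ad}\partial_{ab}-\bar\Phi_{ab}\bar\partial_{ad}$ and $O=\Phi_{cb}\bar\Phi_{cd}$. Then $VO=0$, and we obtain
\[
(E_b-E_d)\,\E[\Phi_{ad}\bar\Phi_{ab}O]=-\lambda\sum_{p\ne a}\E\big[(W_{pa}\Phi_{ad}\bar\Phi_{pb}-W_{ap}\bar\Phi_{ab}\Phi_{pd})\,O\big].
\]
By \eqref{e:ward}, the $p$-th expectation on the right equals
\[
(E_a-E_p)^{-1}\,\E\big[V_{ap}(\Phi_{ad}\bar\Phi_{pb}O)+V_{pa}(\bar\Phi_{ab}\Phi_{pd}O)\big].
\]
The terms in which no derivative falls on $O$ cancel. The others vanish unless $p=c$, in which case they add up to $|\Phi_{ab}|^2|\Phi_{cd}|^2-|\Phi_{ad}|^2|\Phi_{cb}|^2$.
\end{proof}

We now turn to general correlation functions. Let $A$ be a real diagonal $N\times N$ matrix. For $N\times N$ matrices $J,J'$ put
\[
D_z(J,J')=\det\begin{pmatrix}A-z&J\\-J'&A-\bar z\end{pmatrix}.
\]
For a polynomial $p(J,J')$, let $\no p$ be the operator on holomorphic polynomials obtained by replacing $J_{ab}$ by $\Phi_{ab}$ and $J'_{ba}$ by $\partial_{ab}$, with all derivatives on the right.

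\begin{lemma}\label{l:dual}
Let $G$ be an $N\times N$ standard complex Gaussian matrix. Let $(z_1,\dots,z_n)$ have density proportional to $\prod_{i<j}|z_i-z_j|^2e^{-\sum|z_i|^2}$. For all holomorphic polynomials $f,g$,
\[
\E\big[\overline{f(G)}\,g(G)\,D_0(G,G^*)^n\big]=\E\big\langle f,\ \no{D_{z_n}}\cdots\no{D_{z_1}}\,g\big\rangle .
\]
\end{lemma}
\begin{proof}
Take independent matrix variables $J_i,J_i'$ for $1\le i\le n$, and $n\times n$ matrix variables $X,X'$. Consider the determinant of size $2Nn$
\[
\mathcal D=\det\begin{pmatrix}A\otimes1-1\otimes X&\bigoplus_iJ_i\\-\bigoplus_iJ'_i&A\otimes1-1\otimes X'\end{pmatrix}.
\]
The second derivative of a determinant in two of its entries changes sign when their column indices are exchanged. Therefore
\begin{equation}\label{e:exchange}
\frac{\partial^2\mathcal D}{\partial X_{ij}\,\partial X'_{ji}}=L_{ij}\mathcal D,\qquad L_{ij}=\sum_{a,b}\frac{\partial^2}{\partial(J_i)_{ab}\,\partial(J'_j)_{ba}} .
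\end{equation}
By repeated Gaussian integration by parts, averaging a polynomial over a standard Gaussian $X_{ij}$, with $X'_{ji}=\bar X_{ij}$, amounts to applying $\exp(\partial_{X_{ij}}\partial_{X'_{ji}})$ and setting $X_{ij}=X'_{ji}=0$. By \eqref{e:exchange}, on $\mathcal D$ we may apply $\exp(L_{ij})$ instead.

Let $X$ be a standard complex Gaussian matrix and $X'=X^*$. We compute $\E\mathcal D$ at $J_i=J$, $J_i'=J'$ in two ways. Averaging over all entries gives
\[
\E\mathcal D=e^{L}\big[D_0(J,J')^n\big],\qquad L=\sum_{a,b}\partial_{J_{ab}}\partial_{J'_{ba}} .
\]
On the other hand, at these values of $J_i,J_i'$ the function $\mathcal D$ is invariant under unitary conjugation of $X$. By the Schur decomposition \cite[Chapter 6]{HKPV} we may thus take $X$ upper triangular, with diagonal $(z_i)$ and with independent standard Gaussian entries above the diagonal. Averaging over the latter gives
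\[
\E\mathcal D=\E\Big[\exp\Big(\sum_{i<j}L_{ij}\Big)\prod_{i=1}^nD_{z_i}(J_i,J_i')\Big]_{J_i=J,\ J_i'=J'} .
\]
By the Leibniz rule, the bracket is the normally ordered symbol of $\no{D_{z_n}}\cdots\no{D_{z_1}}$. Finally, Gaussian integration by parts in $G$ gives $\E[\overline{f(G)}\,g(G)\,p(G,G^*)]=\langle f,\no{e^Lp}\,g\rangle$ for every polynomial $p$. Taking $p=D_0^n$ finishes the proof.
\end{proof}

The measure \eqref{e:nu} will appear as $n\to\infty$, when $A$ is close to the edge $\sqrt n$ of the points $z_i$. We first describe the limiting space. Let $\gamma$ be the standard Gaussian measure on $\R$. The Bargmann transform
\[
\xi\mapsto f(z)=e^{-z^2/2}\int e^{zs}\xi(s)\,\gamma(\dd s)
\]
is unitary from $L^2(\gamma)$ onto $\cF$. For $\sigma\in\R$ let $\cF_\sigma$ be the image of the functions supported in $(-\infty,2\sigma]$. Its kernel is $e^{z\bar w}\mathcal N(2\sigma-z-\bar w)$, where $\mathcal N$ is the entire extension of the distribution function of $\gamma$.

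\begin{lemma}\label{l:PW}
Every $f\in\cF_\sigma$ satisfies $|f(z)|^2\le\|f\|^2e^{|z|^2-2(\re z-\sigma)_+^2}$. Conversely, an entire function with $\int|f|^2e^{-|z|^2+2(\re z-\sigma)_+^2}\dA<\infty$ belongs to $\cF_\sigma$.
\end{lemma}
\begin{proof}
The first claim follows from the kernel and the bound $\mathcal N(-t)\le e^{-t_+^2/2}$. For the second, $f$ lies in $\cF$ and so is the transform of some $\xi$. Plancherel's theorem gives
\[
\int_\R|f(x+iy)|^2e^{-x^2-y^2}\dd y=\sqrt{2\pi}\int|\xi(s)|^2e^{-2(x-s/2)^2}\gamma(\dd s).
\]
For $s>2\sigma$ the function $e^{2(x-\sigma)_+^2-2(x-s/2)^2}$ is not integrable in $x$. Hence $\xi=0$ almost everywhere on $(2\sigma,\infty)$.
\end{proof}

Define
\[
\cH_{\Lambda,\sigma}=\{f\in\cF_\sigma:\ f\text{ vanishes to order at least $\ell$ at $\delta\ell$, for }1\le\ell\le\Lambda\}.
\]

\begin{proposition}\label{p:formula}
Let $\sigma=-\delta m$ and $0\in S\subset\{a:\ell_a\le\Lambda\}$. For $f,g\in\cP_{S,k}$,
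\begin{equation}\label{e:formula}
\E\big[\overline{f(\varphi^\Lambda)}\,g(\varphi^\Lambda)\big]=\kappa(\cH_{\Lambda,\sigma})^{-k}\,\langle f,\sC(\cH_{\Lambda,\sigma})g\rangle .
\end{equation}
\end{proposition}
\begin{proof}
Here $\Lambda$ and $m$ are fixed. Put $E'_a=\delta E_a=x_a-\sigma$ and $A=\sqrt n+E'$, with $n$ so large that $A>0$. Let $\Phi^{(n)}$ have the law of $G$ reweighted by
\[
D_0(G,G^*)^n\propto\det(1+A^{-1}GA^{-1}G^*)^n .
\]

\textbf{Step 1. The matrix side.} The matrix $Y=n^{1/4}A^{-1/2}\Phi^{(n)}A^{-1/2}$ has density proportional to
\[
\exp\Big(-\sum_{a,b}\Big(E'_a+E'_b+\frac{E'_aE'_b}{\sqrt n}\Big)|Y_{ab}|^2-\Tr V_n(YY^*)\Big),
\]
where
\[
V_n(s)=\sqrt n\,s-n\log\Big(1+\frac s{\sqrt n}\Big)=\int_0^s\frac{t\,\dd t}{1+t/\sqrt n}.
\]
The functions $V_n$ increase to $s^2/2$. For $n\ge n_0$ they are at least $\frac12\sqrt{n_0}\,s-C_{n_0}$, which gives a Gaussian majorant if $n_0$ is large. By dominated convergence, all moments of $Y$ converge to those of $\lambda^{1/4}\Phi$ with $\Phi\sim\nu_{\Lambda,m}$. The same is then true of $n^{-1/4}\Phi^{(n)}$.

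\textbf{Step 2. The particle side.} Let $P(z)=\det(A-z)$ and $s_n=\sigma-\sqrt n$, so that $A_a=x_a-s_n$. We have
\[
D_z=|P(z)|^2\det\big(1+(A-z)^{-1}J(A-\bar z)^{-1}J'\big).
\]
By the Cauchy--Binet formula, $\no{D_z}=|P(z)|^2\,\sT(z+s_n)$ on $\cP_{S,k}$. After reweighting by $\prod_i|P(z_i)|^2$, the points of Lemma \ref{l:dual} form the determinantal process of the space of polynomials of degree less than $n+N$ that are divisible by $P$. Let $\cH^{(n)}$ be the image of this space under the unitary translation $F\mapsto F(z-s_n)e^{s_nz-s_n^2/2}$. It is $S$-admissible. Dividing Lemma \ref{l:dual} by its case $f=g=1$, we get
\[
\E\big[\overline{f(\Phi^{(n)})}\,g(\Phi^{(n)})\big]=\exp\Big(k\int v\rho^{(n)}\dA\Big)\langle f,\sC(\cH^{(n)})g\rangle .
\]
Dividing once more, by the $k$-th power of the case $f=g=\Phi_{00}$, removes the exponential. This is \eqref{e:formula} for the normalized $\Phi^{(n)}$ and the space $\cH^{(n)}$.

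\textbf{Step 3. Convergence of the kernels.} The translated space of all polynomials of degree less than $n+N$ has the kernel
\[
e^{z\bar w}\,e^{-\zeta}\sum_{j<n+N}\frac{\zeta^j}{j!},\qquad\zeta=(z-s_n)(\bar w-s_n).
\]
For real $z,w$ it converges to the kernel of $\cF_\sigma$, by the central limit theorem for the Poisson law. These kernels are locally uniformly bounded, so by Vitali's theorem the convergence is locally uniform on $\C^2$.

Imposing the $N$ vanishing conditions replaces a kernel by a Schur complement, formed with the Gram matrix of the functionals $F\mapsto F^{(j)}(\delta\ell)$, $0\le j<\ell\le\Lambda$. On $\cF_\sigma$ this Gram matrix is invertible, because the functions $s^je^{\delta\ell s}$ are linearly independent on a half-line. So the kernel of $\cH^{(n)}$ converges to that of $\cH_{\Lambda,\sigma}$. Step 1 and Proposition \ref{p:C} now give \eqref{e:formula}.
\end{proof}

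The measure \eqref{e:nu} is invariant under $\Phi\mapsto e^{it}\Phi$. So the left side of \eqref{e:formula} vanishes for homogeneous $f,g$ of different degrees, and \eqref{e:formula} determines all moments. This gives a convergence criterion.

\begin{proposition}\label{p:crit}
Let $(m_\Lambda)$ be any sequence. Suppose that the kernels of $\cH_{\Lambda,-\delta m_\Lambda}$ converge pointwise to the kernel of a closed subspace $\cH\subset\cF$. Then $\varphi^\Lambda$ converges in law in $\mathcal X$, and in the sense of moments, to a field $\varphi$ which satisfies \eqref{e:formula} with $\cH$ in place of $\cH_{\Lambda,\sigma}$. Moreover $\E|\varphi_{ab}|^{2k}\le k!\,(C\ell_a\ell_b)^k$.
\end{proposition}
\begin{proof}
By Lemma \ref{l:schwarz}, $\cH$ is $S$-admissible for every $S$. The moments converge by Propositions \ref{p:C} and \ref{p:formula}. By \eqref{e:mom} we have $\E|\varphi^\Lambda_{ab}|^{2k}\le k!\,(C\ell_a\ell_b)^k$ uniformly in $\Lambda$. So the limiting moments determine the finite-dimensional laws. Also $\E\sum_{a,b}(\ell_a\ell_b)^{-4}|\varphi^\Lambda_{ab}|^2\lesssim1$, which gives tightness in $\mathcal X$.
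\end{proof}

\section{Large $N$ limit of the correlation functions}\label{s:lim}

In this section we verify the hypothesis of Proposition \ref{p:crit} for the counterterm \eqref{e:mass}. Section \ref{s:planar} solves the planar equation. Section \ref{s:weight} turns the solution into a subharmonic weight, and Section \ref{s:conv} uses the weight to identify the limiting space. Throughout, $0<\lambda\le1/\pi$ and
\[
\mu=\delta M,\qquad\sigma=-\delta m_\Lambda,\qquad L=\delta(\Lambda+\tfrac12),\qquad\cH_\Lambda=\cH_{\Lambda,\sigma}.
\]
Implicit constants depend only on $\lambda$.

\subsection{The planar equation}\label{s:planar}
The explicit solution in the next lemma is due to \cite{GHW}. What we need in addition is that the cutoff solutions converge to it.

\begin{lemma}\label{l:planar}
Equation \eqref{e:planar} has a unique solution, and $c_\beta>0$ and $r_\beta>0$ on $(-1,\infty)$. As $\beta\to\infty$, $r_\beta$ converges locally uniformly on $\C\setminus(-\infty,-1]$ to the function $r$ in \eqref{e:r}. The number $\beta_\Lambda$ exists and tends to infinity with $\Lambda$.
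\end{lemma}
\begin{proof}
By Hilbert's inequality, the integral operator in \eqref{e:planar} has norm at most $\pi\lambda\varpi(\beta)<1$ on $L^2(1,\beta)$. Its Neumann series, applied to the constant $1$ and then normalized, gives the unique solution. This solution is positive and depends continuously on $\beta$.

Since $r_\beta(1)=1$, the functions $r_\beta$ are locally uniformly bounded on the slit plane, and $r_\beta\le1$ on $[1,\infty)$. Let $\tilde r$ be a subsequential limit. By dominated convergence we can pass to the limit in
\[
r_\beta(w)=1-\lambda(w-1)\int_1^\beta\frac{\varpi(t)r_\beta(t)}{(t+1)(t+w)}\,\dd t .
\]
Fatou's lemma gives $c:=1-\lambda\int_1^\infty\varpi\tilde r\,(t+1)^{-1}\dd t\ge0$. Thus $\tilde r(w)=c+\lambda\int_1^\infty\varpi\tilde r\,(t+w)^{-1}\dd t$. Since $\tilde r\ge c$ and the integral converges, $c=0$. So $\tilde r$ is a positive solution of
\begin{equation}\label{e:hom}
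\tilde r(w)=\lambda\int_1^\infty\frac{\varpi(t)\tilde r(t)}{t+w}\,\dd t,\qquad\tilde r(1)=1 .
\end{equation}

The function $r$ is also a positive solution. Indeed, it is positive on $(-1,\infty)$ by Euler's integral, bounded near $-1$, and tends to zero at infinity. By \cite[15.2.3 and 15.8.1]{DLMF},
\[
r(-t-i0)-r(-t+i0)=2i\sin(\pi\alpha)\,\varpi(t)r(t)=2\pi i\lambda\,\varpi(t)r(t),\qquad t>1 .
\]
Cauchy's formula therefore gives \eqref{e:hom} for $r$.

To prove uniqueness, let $r_1,r_2$ be positive solutions of \eqref{e:hom} and $w\in(-1,1)$. From $\frac1{(s+w)(t-w)}=\frac1{s+t}\big(\frac1{s+w}+\frac1{t-w}\big)$ we obtain
\[
r_1(w)r_2(-w)=\lambda\int_1^\infty\varpi(t)r_1(t)r_2(t)\Big(\frac1{t+w}+\frac1{t-w}\Big)\dd t .
\]
The right side is symmetric in $r_1,r_2$, so $r_1/r_2$ is even. This ratio is holomorphic in $\re w>-1$, hence it extends to an entire function. For $\re w\ge0$, the numbers $1$ and $(t+w)^{-1}$, $t\ge1$, lie in one closed quadrant. Therefore
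\begin{equation}\label{e:quadrant}
|r_2(w)|\ge r_2(|w|)/\sqrt2,\qquad|r_\beta(w)|\ge r_\beta(|w|)/\sqrt2\qquad(\re w\ge0).
\end{equation}
It follows that $r_1/r_2=O(1+|w|)$. An even entire function with this growth is constant, so $r_1=r_2$. This proves $r_\beta\to r$.

Finally, $(s-1)r_\beta(s)$ increases in $s$, and its limit $(s-1)r(s)$ is unbounded. So the continuous function $(\beta-1)r_\beta(\beta)$ tends to infinity with $\beta$. It is also at most $\beta-1$. The claims on $\beta_\Lambda$ follow.
\end{proof}

\subsection{A subharmonic weight}\label{s:weight}
Let $\beta=\beta_\Lambda$ and
\[
\cR_\Lambda(w)=\mu(w-1)r_\beta(w),\qquad\cR(w)=\mu(w-1)r(w).
\]
By \eqref{e:planar} and \eqref{e:mass},
\begin{equation}\label{e:R}
\cR_\Lambda(w)=\mu c_\beta w+\sigma-\lambda\int_1^\beta\frac{\cR_\Lambda(t)}{t+w}\,\dd t,\qquad\cR_\Lambda(1)=0,\quad\cR_\Lambda(\beta)=L .
\end{equation}
This function is injective on $\re w>-1$. To see it, note first that $\im\cR_\Lambda(w)$ has the sign of $\im w$. If $\im w,\im w'\ge0$, the divided difference
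\[
\mu c_\beta+\lambda\int_1^\beta\frac{\cR_\Lambda(t)\,\dd t}{(t+w)(t+w')}
\]
is positive when $w,w'$ are both real, and has negative imaginary part otherwise. By Hurwitz's theorem $\cR$ is injective too.

Let $\Omega_\Lambda$ and $\Omega$ be the images of $\{\re w>0\}$ under $\cR_\Lambda$ and $\cR$. By \eqref{e:quadrant}, $|\cR_\Lambda(w)|\ge\cR_\Lambda(|w|)/\sqrt2$ for $\re w\ge0$, and likewise for $\cR$. So both maps are proper on the closed half-plane, and the boundaries of $\Omega_\Lambda$ and $\Omega$ are the analytic curves $\cR_\Lambda(i\R)$ and $\cR(i\R)$. The same inequality shows that the preimages of a bounded set stay bounded as $\Lambda\to\infty$. Hence every compact set disjoint from $\overline\Omega$ is disjoint from $\Omega_\Lambda$ for large $\Lambda$.

By \eqref{e:R} we have $\re\cR_\Lambda<\sigma$ on $i\R$, and $\re\cR_\Lambda(w)>\cR_\Lambda(0)=-\mu r_\beta(0)\ge-2\mu$ for $\re w>0$. Thus
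\begin{equation}\label{e:halfplanes}
\{\re z\ge\sigma\}\subset\Omega_\Lambda\subset\{\re z>-2\mu\}.
\end{equation}

Let $\omega_\Lambda$ be the measure $\lambda x\,\dd x$ on $[0,L]$. Put $\varepsilon=\lambda/32$ and
\[
\mathcal C_\Lambda=\{z:\dist(z,[0,L])<\varepsilon|z|\}.
\]

\begin{lemma}\label{l:u}
There are continuous functions $u_\Lambda\ge0$ on $\C$, vanishing outside $\Omega_\Lambda$, with the following properties.
\begin{enumerate}
\item $\Delta u_\Lambda=4\cdot\1_{\Omega_\Lambda}-4\pi\omega_\Lambda$.
\item For fixed $\Lambda$, $u_\Lambda(z)-2(\re z-\sigma)_+^2\to0$ as $|z|\to\infty$.
\item $u_\Lambda(z)\gtrsim|z|^2$ on $\mathcal C_\Lambda$. In particular $\mathcal C_\Lambda\subset\Omega_\Lambda$.
\item $u_\Lambda$ converges locally uniformly to a function $u\ge0$. It vanishes outside $\Omega$, is even in $\im z$ and nonincreasing in $|\im z|$, and satisfies $\partial u=\bar z-\cR(-\cR^{-1}(z))$ on $\Omega\setminus[0,\infty)$.
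\end{enumerate}
\end{lemma}
\begin{proof}
For $z=\cR_\Lambda(w)\in\overline{\Omega_\Lambda}\setminus[0,L]$ put $\cS(z)=\cR_\Lambda(-w)$. Then $\cS(z)=\bar z$ on $\partial\Omega_\Lambda$. By \eqref{e:R} and the substitution $x=\cR_\Lambda(t)$,
\[
\cS(z)-\int\frac{\omega_\Lambda(\dd x)}{z-x}=\sigma-\mu c_\beta w+\lambda\int_1^\beta\cR_\Lambda(t)\Big(\frac1{w-t}-\frac{\cR_\Lambda'(t)}{\cR_\Lambda(w)-\cR_\Lambda(t)}\Big)\dd t .
\]
By injectivity the right side is holomorphic in $\re w>-1$. Let $H$ be a primitive of it in the variable $z$, and define on $\overline{\Omega_\Lambda}$
\[
u_\Lambda(z)=|z|^2-2\int\log|z-x|\,\omega_\Lambda(\dd x)-2\re H(z).
\]
Then $\partial u_\Lambda=\bar z-\cS$ vanishes on the connected curve $\partial\Omega_\Lambda$. We choose the constant in $H$ so that $u_\Lambda=0$ there, and extend $u_\Lambda$ by zero. The extension is $C^1$ across the boundary, which proves (1). It is even in $\im z$.

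By \eqref{e:R},
\begin{equation}\label{e:zS}
z+\cS(z)=2\sigma-\lambda\int_1^\beta\frac{2t\,\cR_\Lambda(t)}{t^2-w^2}\,\dd t .
\end{equation}
So for fixed $\Lambda$ the gradient of $u_\Lambda-2(\re z-\sigma)^2$ is $O(|z|^{-2})$ in $\Omega_\Lambda$. By \eqref{e:R} we also have $\re z-\sigma=\mu c_\beta\re w+o(1)$ at infinity. Integrating from the boundary along the image of a half circle $|w|=\text{const}$, and using \eqref{e:halfplanes}, we obtain (2).

Write $z=x+iy$. In the upper half of $\Omega_\Lambda$ we have $\im w^2>0$, so \eqref{e:zS} gives $\partial_yu_\Lambda=2\im(z+\cS)<0$. Hence $u_\Lambda$ is nonincreasing in $|y|$ on all of $\C$. Together with (2) this shows $u_\Lambda\ge0$.

Let $z\in\mathcal C_\Lambda$. The disc of radius $2\varepsilon|z|$ around $z$ has $\omega_\Lambda$-mass at least $\lambda\varepsilon|z|^2/2$. Apply the Poisson--Jensen formula on the disc of radius $s=4\varepsilon|z|$ around $z$. By (1) and $u_\Lambda\ge0$,
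\[
u_\Lambda(z)\ge-s^2+2\int\log_+\frac s{|z-x|}\,\omega_\Lambda(\dd x)\ge\lambda\varepsilon\big(\log2-\tfrac12\big)|z|^2 .
\]
This is (3).

For (4), fix a large disc and subtract from $u_\Lambda$ the logarithmic potential of the restriction of $\Delta u_\Lambda$ to it. By (1) these potentials are uniformly bounded and equicontinuous on the disc. The differences are harmonic, uniformly bounded below, and bounded at the point $-2\mu$. By Harnack's inequality, $(u_\Lambda)$ is precompact for locally uniform convergence. Any limit is continuous and vanishes outside $\Omega$. By Lemma \ref{l:planar} it has the stated derivative on the connected set $\Omega\setminus[0,\infty)$. These properties determine it.
\end{proof}

We now replace the line charge by the actual charges. Put
\begin{equation}\label{e:psi}
\fe_\Lambda(z)=\sum_{\ell=1}^\Lambda\ell\log\Big|1-\frac z{\delta\ell}\Big|-\int\log\Big|1-\frac zx\Big|\,\omega_\Lambda(\dd x),\qquad\psi_\Lambda=|z|^2-u_\Lambda+2\fe_\Lambda .
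\end{equation}
By Lemma \ref{l:u}(1), $\psi_\Lambda$ is subharmonic. Its Laplacian is $4\cdot\1_{\C\setminus\Omega_\Lambda}$ plus a point mass $4\pi\ell$ at each $\delta\ell$, $\ell\le\Lambda$. Lemma \ref{l:EM} gives $\fe_\Lambda\le C(1+|z|)$ everywhere, and
\begin{equation}\label{e:ebounds}
-\tfrac18\log(1+|z|)-C\le\fe_\Lambda(z)\le-\tfrac1{12}\log(1+|z|)+C\qquad\text{for }z\notin\mathcal C_\Lambda .
\end{equation}
Combining these bounds with $u_\Lambda\ge0$ and Lemma \ref{l:u}(3), we obtain
\begin{align}
\psi_\Lambda(z)+\tfrac1{12}\log(1+|z|^2)&\le|z|^2+C&&\text{for all }z,\label{e:up}\\
\psi_\Lambda(z)+\tfrac14\log(1+|z|)&\ge|z|^2-C&&\text{for }z\notin\Omega_\Lambda .\label{e:low}
\end{align}
By Lemmas \ref{l:u}(4) and \ref{l:EM} there is a function $\psi=|z|^2-u+2\fe$ such that $\psi_\Lambda-\psi\to0$ locally uniformly. The logarithmic poles cancel in this difference. The bound \eqref{e:low} holds for $\psi$ outside $\overline\Omega$.

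\subsection{Convergence of the kernels}\label{s:conv}
The next two lemmas compare $\cH_\Lambda$ with the weight $\psi_\Lambda$, first from above and then from below.

\begin{lemma}\label{l:upper}
Every $f\in\cH_\Lambda$ satisfies $|f(z)|^2\lesssim\|f\|^2(1+\mu+|z|)^{1/4}e^{\psi_\Lambda(z)}$ for all $z\in\C$.
\end{lemma}
\begin{proof}
Let $\|f\|=1$. Outside $\Omega_\Lambda$ the claim follows from \eqref{e:low}. On $\overline{\Omega_\Lambda}$, the quantity $|z+3\mu+1|$ is comparable to $1+\mu+|z|$, by \eqref{e:halfplanes}. The function
\[
\log|f(z)|^2-\psi_\Lambda(z)-\tfrac14\log|z+3\mu+1|
\]
is subharmonic in $\Omega_\Lambda$, because the zeros of $f$ cancel the poles of $\psi_\Lambda$. On $\partial\Omega_\Lambda$ it is at most $C$, by \eqref{e:low}. Its upper limit at infinity is at most $C$, by Lemma \ref{l:PW}, Lemma \ref{l:u}(2) and \eqref{e:ebounds}. Here $C$ depends only on $\lambda$. The maximum principle finishes the proof.
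\end{proof}

We use H\"ormander's theorem \cite[Theorem 2.2.1$'$]{Hor} in the following form. Let $\Psi$ be subharmonic on $\C$ with $\Delta\Psi\ge\tau$, where $\tau$ is positive and continuous. If the right side below is finite, the equation $\bar\partial g=F$ has a solution with
\[
\int|g|^2e^{-\Psi}\dA\le C\int|F|^2e^{-\Psi}\tau^{-1}\dA,
\]
where $C$ is an absolute constant. We take
\[
\tau(z)=\tfrac13(1+|z|^2)^{-2}+\min\{1,(-2\mu-\re z)_+\}.
\]

\begin{lemma}\label{l:lower}
Let $F\in C_c^\infty(\C)$ be such that $|F|^2e^{-\psi}$ and $|\bar\partial F|^2e^{-\psi}$ are bounded. Then, with the distance taken in $L^2(e^{-|z|^2}\dd A)$,
\[
\limsup_{\Lambda\to\infty}\dist(F,\cH_\Lambda)^2\lesssim\int|\bar\partial F|^2e^{-\psi}\tau^{-1}\dA .
\]
\end{lemma}
\begin{proof}
Let $\Psi=\psi_\Lambda+\frac1{12}\log(1+|z|^2)$. Then $\Delta\Psi\ge\tau$ by \eqref{e:halfplanes}. For large $\Lambda$ let $g$ be H\"ormander's solution of $\bar\partial g=\bar\partial F$. The function $f=F-g$ is entire, and $\int|f|^2e^{-\Psi}\dA<\infty$.

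Near $\delta\ell$ the weight $e^{-\Psi}$ is comparable to $|z-\delta\ell|^{-2\ell}$, so $f$ vanishes there to order at least $\ell$. By Lemma \ref{l:u}(2) and \eqref{e:ebounds} we have $\Psi\le|z|^2-2(\re z-\sigma)_+^2+C_\Lambda$, so $f\in\cF_\sigma$ by Lemma \ref{l:PW}. Thus $f\in\cH_\Lambda$. By \eqref{e:up},
\[
\|F-f\|^2\lesssim\int|g|^2e^{-\Psi}\dA\lesssim\int|\bar\partial F|^2e^{-\psi_\Lambda}\tau^{-1}\dA .
\]
Finally, $\psi_\Lambda-\psi\to0$ uniformly on the support of $F$.
\end{proof}

Fix a smooth function $0\le\chi\le1$, compactly supported in the open unit disc and equal to $1$ for $|z|\le\frac12$.

\begin{theorem}\label{t:kernel}
The space
\[
\cH_\infty=\Big\{f\in\cF:\ \sup_z\,|f(z)|^2e^{-\psi(z)}(1+|z|)^{-1/4}<\infty\Big\}
\]
is closed, and the kernels of $\cH_\Lambda$ converge pointwise to its kernel. Its density $\rho_\infty$ satisfies
\begin{align}
\rho_\infty(z)&\lesssim(1+\mu+|z|)^{1/4}e^{-u(z)+C|z|}&&\text{for all }z,\label{e:hole}\\
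1-\rho_\infty(z)&\lesssim|z|^5e^{-s^2/4}&&\text{if }\dist(z,\Omega)\ge s\ge1 .\label{e:bulk}
\end{align}
\end{theorem}
\begin{proof}
By Lemma \ref{l:upper}, every weak subsequential limit of a bounded sequence $f_\Lambda\in\cH_\Lambda$ lies in $\cH_\infty$.

Conversely, we show that $\dist(f,\cH_\Lambda)\to0$ for every $f\in\cH_\infty$. Let $\chi_1$ be a smooth function equal to $(1+z)^{-3}$ for $|z+1|\ge\frac12$. For $p\ge4\mu+2$ and $p'\ge4p$ put
\[
F(z)=\chi_1(z/p)\,\chi(z/p')\,f(z).
\]
The support of $\bar\partial F$ has two parts.
\begin{itemize}
\item On the disc $|z+p|\le p/2$ we have $\tau\ge1$ and $|\bar\partial F|\lesssim|f|/p$. Also $e^{-\psi}\lesssim p^{1/4}e^{-|z|^2}$ by \eqref{e:low}.
\item On the annulus $p'/2\le|z|\le p'$ we have $\tau^{-1}\lesssim p'^4$ and $|\bar\partial F|^2e^{-\psi}\le C_f\,p^6p'^{-8+1/4}$.
\end{itemize}
Lemma \ref{l:lower} therefore gives
\[
\limsup_{\Lambda\to\infty}\dist(F,\cH_\Lambda)^2\lesssim\|f\|^2p^{-7/4}+C_f\,p^6p'^{-7/4}.
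\]
Let $p'\to\infty$ and then $p\to\infty$. Then $F\to f$ in norm by dominated convergence, and the claim follows.

Let $\sP_\Lambda$ be the projection onto $\cH_\Lambda$. Take $g\in\cF$ and let $g'$ be a weak subsequential limit of $\sP_\Lambda g$. By the first paragraph $g'\in\cH_\infty$, and by the second $g-g'\perp\cH_\infty$. Hence $\cH_\infty$ is closed, and $\sP_\Lambda$ converges weakly on $\cF$ to the projection onto it. Testing against the reproducing kernels of $\cF$ gives the pointwise convergence.

The bound \eqref{e:hole} follows from Lemma \ref{l:upper} and $\fe_\Lambda\le C(1+|z|)$. To prove \eqref{e:bulk} at a point $z_0$, let $k(z)=e^{z\bar z_0-|z_0|^2/2}$. Then
\[
|k(z)|^2e^{-|z|^2}=e^{-|z-z_0|^2},\qquad1-\rho_\infty(z_0)=\lim_{\Lambda\to\infty}\dist(k,\cH_\Lambda)^2 .
\]
Apply Lemma \ref{l:lower} to $F=\chi((z-z_0)/s)\,k$, for which $\|F-k\|^2\le e^{-s^2/4}$. Since $0\in\Omega$ we have $s\le|z_0|$. So $e^{-\psi}\tau^{-1}\lesssim|z_0|^5e^{-|z|^2}$ on the support of $F$, and \eqref{e:bulk} follows.
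\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
Part (1) follows from Theorem \ref{t:kernel} and Proposition \ref{p:crit}. Part (3) follows from Lemma \ref{l:DS} and the convergence of moments.

For part (2), apply \eqref{e:bulk} far out on the negative axis to see that $\cH_\infty\ne\{0\}$. Since $h_{aa}>0$, the operator $Q_{aa}$ of this space is nonnegative and nonzero. Let $q_j\ge0$ be its eigenvalues. By \eqref{e:det2} and \eqref{e:formula},
\[
\frac{\E|\varphi_{aa}|^4}{2(\E|\varphi_{aa}|^2)^2}=\frac{\det_2(1+2Q_{aa})}{\det_2(1+Q_{aa})^2}=\prod_j\frac{1+2q_j}{(1+q_j)^2}<1 .
\]
The law of $\varphi_{aa}$ is rotation invariant, so this ratio would equal $1$ if $\varphi$ were Gaussian.
\end{proof}

\section{Asymptotics of the two-point function}\label{s:two}

In this section we prove Theorem \ref{t:2}. We write $\rho=\rho_\infty$ and $\kappa=\kappa(\cH_\infty)$. By \eqref{e:det2} and Proposition \ref{p:crit},
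\begin{equation}\label{e:G}
\E|\varphi_{ab}|^2=\kappa^{-1}{\det}_2(1+Q_{ab})\exp\int(h_{ab}-v)\rho\dA .
\end{equation}
We first show that $\rho$ is close to $\1_\cW$ at large distances. In the next lemma and in the proof of part (1), constants may depend on $M$.

\begin{lemma}\label{l:wedge}
Let $\lambda<1/\pi$ and $\eta=(1-2\alpha)/3$. Then $|\rho(z)-\1_\cW(z)|\lesssim e^{-|z|}$ whenever $\big||\arg z|-\vartheta\big|\ge|z|^{-\eta}$. In particular $\int v\,|\rho-\1_\cW|\dA<\infty$.
\end{lemma}
\begin{proof}
We may assume that $|z|$ is large and $\im z\ge0$. By \cite[15.8.2]{DLMF} there is $c>0$ such that, uniformly on the slit plane,
\begin{equation}\label{e:Rinf}
\cR(w)=c\,w^{1-\alpha}\big(1+O(|w|^{-3\eta})\big),\qquad|w|\to\infty .
\end{equation}
So $|\arg z|\le\vartheta+O(|z|^{-3\eta})$ on $\Omega$, and $|\arg z|=\vartheta+O(|z|^{-3\eta})$ on $\partial\Omega$.

If $\arg z\ge\vartheta+|z|^{-\eta}$, then $\dist(z,\Omega)\gtrsim|z|^{1-\eta}$. Since $2-2\eta>1$, the claim follows from \eqref{e:bulk}.

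Now let $\arg z\le\vartheta-|z|^{-\eta}$. Consider the points $z'$ vertically above $z$ with $\vartheta-\arg z'\in[\frac12|z|^{-\eta},|z|^{-\eta}]$. They form a segment in $\Omega$ of length $\gtrsim|z|^{1-\eta}$, on which $|z'|$ is comparable to $|z|$. By \eqref{e:Rinf}, on this segment
\[
\cR(-\cR^{-1}(z'))=e^{-2i\vartheta}z'+O(|z|^{1-3\eta}).
\]
Lemma \ref{l:u}(4) then gives
\[
-\partial_yu(z')=4|z'|\cos\vartheta\,\sin(\vartheta-\arg z')+O(|z|^{1-3\eta})\gtrsim|z|^{1-\eta}.
\]
Since $u$ is nonnegative and nonincreasing in $y\ge0$, we get $u(z)\gtrsim|z|^{2-2\eta}$. The claim now follows from \eqref{e:hole}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
(1) Let $s=x_a+x_b\to\infty$ and $D=\{|\arg z|<\vartheta/2\}$. By Lemmas \ref{l:wedge} and \ref{l:schwarz},
\[
|h_{ab}|\rho\lesssim\frac{e^{-|z|}}{(1+|z-x_a|)(1+|z-x_b|)}\quad\text{on }D .
\]
Outside $D$ we have directly
\[
|h_{ab}|\lesssim\frac1{(1+|z|)(s+|z|)} .
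\]
Hence $\int_D|h_{ab}|\rho\dA\to0$ and $\int_{\C\setminus D}|h_{ab}|^2\dA\to0$. By \eqref{e:norms}, $\|Q_{ab}\|_2\to0$. The same bounds, Lemma \ref{l:wedge} and dominated convergence give $\int|h_{ab}|\,|\rho-\1_\cW|\dA\to0$. So \eqref{e:G} becomes
\[
\E|\varphi_{ab}|^2=(c'+o(1))\exp\int_\cW(h_{ab}-v)\dA,\qquad c'=\kappa^{-1}\exp\int v\,(\1_\cW-\rho)\dA>0 .
\]
The sector $\cW$ has opening $\pi(1+\alpha)$. By scaling and a direct integration,
\[
\int_\cW\Big(h_{ab}-\frac1{s^2+|z|^2}\Big)\dA=\log\Gamma\Big(\frac{x_a}s\Big),\qquad\int_\cW\Big(\frac1{s^2+|z|^2}-v\Big)\dA=-(1+\alpha)\log s .
\]
This proves the formula. The integral defining $\Gamma$ is real by the symmetry $z\mapsto\bar z$. It is continuous on $[0,1]$ because its integrand is $O(|z|^{-1}(1+|z|)^{-2})$, uniformly in $t$.

(2) Now $\mu\to\infty$, with $x_a/\mu\to s$, $x_b/\mu\to t$ and $x_0/\mu\to0$. We have $\Omega=\mu\Omega^{(1)}$. By Lemma \ref{l:u}(4), $u(z)=\mu^2u^{(1)}(z/\mu)$, where $u^{(1)}$ corresponds to $\mu=1$.

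In the upper half of $\Omega^{(1)}$, the function $\partial_yu^{(1)}$ is harmonic and nonpositive. It is not identically zero, because $\Delta u^{(1)}$ has a singular part on the positive axis. So it is strictly negative, and $u^{(1)}>0$ on $\Omega^{(1)}$. The constants in \eqref{e:hole} and \eqref{e:bulk} do not depend on $\mu$. Therefore $\rho(\mu z)\to1$ outside $\overline{\Omega^{(1)}}$, and $\rho(\mu z)=O(e^{-c\mu^2})$ on each compact subset of $\Omega^{(1)}$.

Let $D\subset\Omega^{(1)}$ be a compact neighbourhood of $\{0,s,t\}$. Using Lemma \ref{l:schwarz} near the poles, we get
\[
\int_{\mu D}(|h_{ab}|+h_{00})\rho\dA\to0,\qquad\int_{\C\setminus\mu D}(|h_{ab}|^2+h_{00}^2)\dA=O(\mu^{-2}).
\]
So $Q_{ab}$ and $Q_{00}$ tend to zero in Hilbert--Schmidt norm. Dividing \eqref{e:G} by the case $a=b=0$, which equals one, we find
\[
\E|\varphi_{ab}|^2=(1+o(1))\exp\int_{\C\setminus\mu D}(h_{ab}-h_{00})\rho\dA .
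\]
After the substitution $z\mapsto\mu z$ the integrand is $O((1+|z|)^{-3})$. Dominated convergence completes the proof.
\end{proof}

\section{Triviality above the critical coupling}\label{s:triv}

For $\lambda>1/\pi$ the charges are too dense to be zeros of a nonzero function in $\cF$. This gives Theorem \ref{t:3}.

\begin{lemma}\label{l:carleman}
Let $\lambda>1/\pi$. If $f\in\cF$ vanishes to order at least $\ell$ at $\delta\ell$ for every $\ell\ge1$, then $f=0$.
\end{lemma}
\begin{proof}
Suppose $\|f\|=1$, and put $F(\zeta)=f(\sqrt\zeta)$ for $\re\zeta\ge0$. Then $\log|F(\zeta)|\le|\zeta|/2$. Carleman's formula \cite[\S3.7]{Tit} states that, as $R\to\infty$,
\begin{align*}
\sum_j\Big(\frac1{|\zeta_j|}-\frac{|\zeta_j|}{R^2}\Big)\cos\arg\zeta_j
&=\frac1{\pi R}\int_{-\pi/2}^{\pi/2}\log|F(Re^{it})|\cos t\,\dd t\\
&\quad+\frac1{2\pi}\int_1^R\Big(\frac1{y^2}-\frac1{R^2}\Big)\log|F(iy)F(-iy)|\,\dd y+O(1),
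\end{align*}
where $\zeta_j$ are the zeros of $F$ with $\re\zeta_j>0$ and $1<|\zeta_j|<R$. The right side is at most $\frac1{2\pi}\log R+O(1)$. All terms on the left are nonnegative, and the zeros $\ell^2/\lambda$, of multiplicity $\ell$, contribute $\frac\lambda2\log R-O(1)$. Hence $\lambda\le1/\pi$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3}]
By Lemma \ref{l:carleman}, every bounded sequence $f_\Lambda\in\cH_{\Lambda,-\delta m_\Lambda}$ converges weakly to zero. So the kernels of these spaces converge pointwise to zero, and Proposition \ref{p:crit} applies with $\cH=\{0\}$. The corresponding point process is empty. Thus $\sC(\cH)$ is the identity and $\kappa(\cH)=1$. The limiting moments are $\langle f,g\rangle$, which are those of independent standard complex Gaussian variables.
\end{proof}

\appendix
\section{Discrete and continuous charges}\label{s:app}

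Here we prove the estimates on the function $\fe_\Lambda$ of \eqref{e:psi} that were used in Section \ref{s:weight}.

\begin{lemma}\label{l:EM}
With constants depending only on $\lambda$, we have $\fe_\Lambda(z)\le C(1+|z|)$ on $\C$, and
\[
\fe_\Lambda(z)=-\tfrac1{12}\log(1+|z|)-\tfrac1{24}\log(1+|z|/L)+O(1)\qquad\text{for }z\notin\mathcal C_\Lambda .
\]
Moreover there is a function $\fe$ such that $\fe_\Lambda-\fe\to0$ locally uniformly.
\end{lemma}
\begin{proof}
Put $\zeta=z/\delta$, $g(s)=s\log|1-\zeta/s|$ and $I_\ell=[\ell-\frac12,\ell+\frac12]$. Then
\begin{equation}\label{e:cells}
\fe_\Lambda(z)=\sum_{\ell=1}^\Lambda\Big(g(\ell)-\int_{I_\ell}g\Big)-\int_0^{1/2}g,\qquad g''(s)=-\re\frac{\zeta^2}{s(s-\zeta)^2}.
\end{equation}
If $\dist(\zeta,I_\ell)\ge1$, the $\ell$-th term is $O(|\zeta|^2\ell^{-1}|\ell-\zeta|^{-2})$ by the midpoint rule. This proves the convergence, and shows that these terms sum to $O(1+|\zeta|)$. There are at most four other values of $\ell$. They satisfy $\ell\le|\zeta|+2$, and each of their terms is at most $C\ell$. Also $-\int_0^{1/2}g\le C$. This proves the upper bound.

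Let $z\notin\mathcal C_\Lambda$. Then $|s-\zeta|\gtrsim s+|\zeta|$ for $0\le s\le\Lambda+\frac12$. Hence both $g(s)/s$ and $g'(s)$ equal $\log(1+|\zeta|/s)+O(1)$, and $g'''(s)=O(s^{-2})$. By Taylor's formula,
\[
g(\ell)-\int_{I_\ell}g=-\frac1{24}\int_{I_\ell}g''+O(\ell^{-2}).
\]
So the sum in \eqref{e:cells} equals $\frac1{24}\big(g'(\frac12)-g'(\Lambda+\frac12)\big)+O(1)$. Finally $\int_0^{1/2}g=\frac18\log(1+|\zeta|)+O(1)$, and $\frac1{24}-\frac18=-\frac1{12}$.
\end{proof}

\end{document}
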